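\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Proper actions of Zariski-dense subgroups\\ of non-reductive algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
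\maketitle

\begin{abstract}
For a non-amenable real linear algebraic group $G$ with arbitrary unipotent radical, acting on an arbitrary locally compact space, we give a necessary and sufficient criterion for existence of a Zariski-dense subgroup that acts properly discontinuously. (If the radical of $G$ contains a split torus, the subgroup is subject to one more density condition.) The criteria of Benoist for reductive homogeneous spaces and of Smilga for affine spaces are particular cases. We also obtain counterexamples to Milnor's conjecture of a new kind, starting in dimension $7$, whose Margulis invariants take both signs.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Let a real algebraic group $G$ act on a space $\mc X$. Does $G$ have a Zariski-dense subgroup that acts properly discontinuously on $\mc X$? This question has been studied in two settings, by different means.

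In the first, $G$ is reductive and $\mc X=G/H$. Benoist \cite{Ben96} and Kobayashi \cite{Kob96} showed that properness can be read from the Cartan projection, and Benoist deduced an answer in terms of the longest element $w_0$ of the Weyl group. See \cite{Kob25} for a survey.

In the second, $\mc X$ is an affine space. Auslander's conjecture \cite{Aus64} predicts that properly discontinuous affine groups with compact quotient are virtually solvable. Milnor \cite{Mil77} asked whether compactness is needed, and Margulis \cite{Mar83} showed that it is, by making a free group act properly on $\RR^3$. Abels, Margulis and Soifer \cite{AMS02,AMS11} then answered the question for $\SO(p,q)\ltimes\RR^{p+q}$. For $G=S\ltimes V$ with $S$ semisimple, Smilga found a sufficient condition, again involving $w_0$. He proved it for the adjoint representation \cite{Smi14}, then for the representations that he calls non-swinging \cite{Smi16a}, then for all representations \cite{Smi16b}. He conjectured that it is necessary, and obtained a partial converse in \cite{Smi18}. See \cite{DDGS} for a survey.

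In \cite{Smi18}, Smilga poses the problem for any real algebraic group. This is its natural generality, since the Zariski closure of an affine group may have a complicated unipotent radical. In that generality the Cartan projection is not available, and the Margulis invariant, on which the affine results above rest, turns out not to decide properness.

In this paper we give a criterion that allows any unipotent radical and any space $\mc X$. In particular it applies to $G/H$ for every closed subgroup $H$.

\subsection{Basic notations}

Throughout, $G$ is the identity component of the group of real points of a connected linear algebraic group. We fix a Levi decomposition $G=S\ltimes U$, with $S$ reductive and $U$ unipotent. We assume that $[S,S]$ is noncompact; otherwise $G$ is amenable and has no discrete nonabelian free subgroup. Lie algebras are denoted by gothic letters, and identity components by a superscript $0$.

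We choose in $S$ a maximal compact subgroup $K$, a compatible Cartan subspace $\mf a$ and a system of positive restricted roots (see \cite{Kna02}). We denote:
\begin{itemize}
\item by $A$ the group $\exp\mf a$, and by $\mf a^{++}$ the open dominant Weyl chamber;
\item by $M$ the centralizer of $\mf a$ in $K$, and by $L$ the group $MA$;
\item by $w_0$ the longest element of the restricted Weyl group; a \emph{lift} of $w_0$ is an element of $K$ that normalizes $\mf a$ and induces $w_0$;
\item by $\mf b$ and $\mf t$ the eigenspaces of $w_0$ in $\mf a$ for the eigenvalues $-1$ and $+1$;
\item by $Z$ and $U^{\mf b}$ the centralizers of $\mf b$ in $G$ and in $U$.
\end{itemize}
As $\mf b$ meets $\mf a^{++}$, we have $Z=L\ltimes U^{\mf b}$; so $Z$ is a compact extension of a solvable group. A vector $X_0\in\mf b\cap\mf a^{++}$ is \emph{generic} if its centralizer in $\mf g$ is $\mf z$. This excludes finitely many hyperplanes of $\mf b$.

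\begin{definition}
An element $y\in Z$ is \emph{symmetric} if:
\begin{itemize}
\item $y=\exp(X_0)u$, with $X_0$ generic and $u\in U^{\mf b}$;
\item $y$ commutes with $M^0$;
\item $wyw^{-1}=y^{-1}$ for some lift $w$ of $w_0$.
\end{itemize}
\end{definition}

\begin{definition}
A subgroup $\Gamma\subset G$ is \emph{full} if it is Zariski-dense and $A$ is contained in the closure of $\Gamma\,[G,G]$ for the usual topology.
\end{definition}

If $S$ has compact center, for example if $S$ is semisimple, then $A\subset[G,G]$ and \emph{full just means Zariski-dense}.

A subset $\mc P\subset G$ \emph{acts properly} on $\mc X$ if, for every compact set $C\subset\mc X$, the set of $g\in\mc P$ with $gC\cap C\neq\emptyset$ is relatively compact in $G$. For a discrete subgroup, this is proper discontinuity. We write $\mc P\prec\mc P'$ if $\mc P\subset C\mc P'C$ for some compact set $C\subset G$. In that case, if $\mc P'$ acts properly, so does $\mc P$.

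\subsection{Statement of main result}

\begin{mainthm}
Let $G$ act continuously on a locally compact Hausdorff space $\mc X$. The following are equivalent:
\begin{enumerate}
\item some full subgroup of $G$ acts properly discontinuously on $\mc X$;
\item for every $k\geq2$, there is a nonempty open subset of $G^k$ all of whose points freely generate discrete groups acting properly discontinuously on $\mc X$;
\item some open subsemigroup of $G$ containing a symmetric element acts properly on $\mc X$;
\item some open subsemigroup of $Z$ containing a symmetric element acts properly on $\mc X$.
\end{enumerate}
\end{mainthm}

Condition (iv) no longer involves discrete groups. It only concerns products of small perturbations of a single element of the amenable group $Z$. The theorem follows from two statements in which $\mc X$ does not appear.

\begin{theorem}\label{thmA}
For every full subgroup $\Gamma\subset G$, there is an open subsemigroup $\mc P\subset Z$ that contains a symmetric element and satisfies $\mc P\prec\Gamma$.
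\end{theorem}

\begin{theorem}\label{thmB}
Let $\mc P\subset Z$ be an open subsemigroup that contains a symmetric element, and let $k\geq2$. There is a nonempty open subset of $G^k$ each of whose points freely generates a discrete group $\Gamma$ with $\Gamma\prec\mc P$.
\end{theorem}

When $G$ is semisimple, we have $Z=MA$, and a small neighborhood of a symmetric element $\exp(X_0)$ generates, up to a compact set, a narrow cone around $X_0$. The two theorems are thus a non-reductive counterpart of Benoist's theory of the limit cone \cite{Ben97}, and the Main Theorem extends the criterion of \cite{Ben96} for Zariski-dense subgroups.

For affine spaces, condition (iv) gives back the theorems of \cite{Smi16a,Smi16b} in a few lines, along with converses. We write $V^L$ for the space of $L$-fixed vectors of a representation $V$. We call $V$ \emph{non-swinging} if $w_0$ fixes none of its nonzero restricted weights.

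\begin{corollary}\label{corAff}\leavevmode
\begin{enumerate}
\item Let $V$ be a representation of a connected noncompact semisimple linear group $S$. Some subgroup of $S\ltimes V$ with Zariski-dense linear part acts properly discontinuously on $V$ if and only if $w_0$ acts nontrivially on $V^L$.
\item Let $\Gamma$ be a properly discontinuous group of affine maps of $V$ that is not virtually solvable. Let $S$ be a maximal connected semisimple subgroup of its Zariski closure. If $V$ is non-swinging for $S$, then $w_0$ acts nontrivially on $V^L$.
\end{enumerate}
\end{corollary}

For semisimple linear parts, swinging was only a technical obstacle. In the presence of a unipotent radical it is a source of proper actions, and the hypothesis in (ii) cannot be removed.

\begin{theorem}\label{thmHeis}
Let $n\geq3$ be odd, and let $H_{2n+1}$ be the Heisenberg group of dimension $2n+1$. The group $\SL_n(\RR)\ltimes H_{2n+1}$ acts affinely on $H_{2n+1}\simeq V=(\RR^n)^*\oplus\RR^n\oplus\RR$. It has a Zariski-dense free subgroup that acts properly discontinuously, although $w_0$ acts trivially on $V^L$.
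\end{theorem}

A generic element $\gamma$ of this subgroup preserves a unique line parallel to $V^L=\RR$. It translates this line by a number $\alpha(\gamma)$, its Margulis invariant, and $\alpha(\gamma^{-1})=-\alpha(\gamma)$. In all the constructions recalled above, by contrast, the Margulis invariants lie in a half-space.

\begin{remark}
Our criterion does not detect compactness of the quotient, and it does not settle Auslander's conjecture.
\end{remark}

\subsection{Strategy of the proof}

We replace both the Jordan projection and the Margulis invariant by the middle term $z(g)\in Z$ of a Bruhat decomposition $g\in N^-ZN^+$. For strongly contracting elements, $z(gh)$ equals $z(g)\,c\,z(h)$ with $c$ bounded. This is a noncommutative form of the approximate additivity used in \cite{Mar83,Ben96,Smi16a}. Two difficulties are new.
\begin{itemize}
\item A bounded error in the middle of a long product in $Z$ has an unbounded effect. So to prove Theorem~\ref{thmA} we do not compute long products. We build a word letter by letter, each time correcting the error made so far. At large scale, such words fill a semigroup with nonempty interior in a graded nilpotent group. Here we borrow Pansu's rescaling \cite{Pan83} and Krener's accessibility argument \cite{Kre74}. An interior point leaves enough room to correct errors forever, and it provides $y$.
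\item A symmetric element need not commute with all of $M$. So to prove Theorem~\ref{thmB} we must control the connected components of $Z$ in which the errors lie. We do it by placing the generators in a suitable relative position.
\end{itemize}

\subsection{Plan of the paper}

Section~\ref{sec:contr} studies products of contracting elements. In Sections~\ref{sec:rot} and~\ref{sec:drift}, we show that a full subgroup can steer the reductive part of $z(g)$, and can move its nilpotent part in a spanning set of directions. Section~\ref{sec:track} proves Theorem~\ref{thmA}. Section~\ref{sec:constr} proves Theorem~\ref{thmB} and the Main Theorem. Section~\ref{sec:affine} treats affine actions.

\section{Products of contracting elements}\label{sec:contr}

In this section we fix a generic vector $X_0$ and a $K$-invariant Euclidean norm on $\mf g$.

\subsection{Bruhat coordinates}

Let $\mf n^+$ and $\mf n^-$ be the sums of the eigenspaces of $X_0$ in $\mf g$ with positive and negative eigenvalues, and let $N^\pm=\exp\mf n^\pm$. These groups are normalized by $Z$ and exchanged by the lifts of $w_0$. The set $\mc O=N^-ZN^+$ is Zariski-open in $G$. Each $g\in\mc O$ has a unique expression
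\[g=e^{\xi^-(g)}\,z(g)\,e^{\xi^+(g)},\qquad \xi^\pm(g)\in\mf n^\pm,\quad z(g)\in Z,\]
and the three coordinates are regular maps on $\mc O$ (\cite{CGP}, Proposition~2.1.8). We set
\[s(g)=\max\bigl(\|\Ad z(g)|_{\mf n^-}\|,\ \|\Ad z(g)^{-1}|_{\mf n^+}\|\bigr),\qquad \sigma^\pm(g)=|\xi^\pm(g)|+s(g).\]
The function $s$ is positive, and submultiplicative on $Z$. A sequence $(g_n)$ is \emph{contracting} if it eventually lies in $\mc O$ and $\sigma^\pm(g_n)\to0$.

Let $\mf c\subset\mf a^{++}$ be the open cone where all weights of $\mf n^+$ are positive and all weights of $\mf n^-$ are negative. For $z\in M\exp(X)U^{\mf b}$, the eigenvalues of $\Ad z$ on $\mf n^\pm$ have moduli $e^{\lambda(X)}$, where $\lambda$ runs over the weights. So $(z^n)$ is contracting if and only if $X\in\mf c$.

We shall also need the structure of $M$. For a restricted root $\beta$ with coroot $\beta^\vee$, put $m_\beta=\exp(i\pi\beta^\vee)$. These elements lie in $M$ and generate a finite abelian group $F$, with
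\begin{equation}\label{eq:M}
M=M^0F
\end{equation}
(\cite{Kna02}, Theorems~7.53 and~7.55). The group $F$ acts on every restricted weight space by scalars, and trivially on the zero weight space.

\subsection{Products}

\begin{lemma}\label{lem:prod}
For $r>0$ small enough, $G^+=\{g\in\mc O\mid\sigma^\pm(g)<r\}$ is an open subsemigroup of $G$, and for $g,h\in G^+$:
\begin{enumerate}
\item $\sigma^-(gh)\leq\sigma^-(g)$, $\ \sigma^+(gh)\leq\sigma^+(h)$ and $s(gh)\leq\frac12s(g)$;
\item $z(gh)=z(g)\,c(g,h)\,z(h)$, where $c(g,h)=z\bigl(e^{\xi^+(g)}e^{\xi^-(h)}\bigr)$.
\end{enumerate}
The error $c(g,h)$ stays in a compact set. It tends to $1$, uniformly in the other variable, when $\xi^+(g)$ or $\xi^-(h)$ tends to $0$.
\end{lemma}

\begin{proof}
Take $r\leq\frac16$ so small that the following hold. For $\xi^\pm\in\mf n^\pm$ of norm at most $r$, we have $e^{\xi^+}e^{\xi^-}=e^{\eta^-}ce^{\eta^+}\in\mc O$ with $|\eta^\pm|\leq2r$ and $s(c)\leq2$. For $\xi,\eta\in\mf g$ of norm at most $2r$, the logarithms of $e^\xi e^\eta$ and $e^\eta e^\xi$ have norm at most $|\xi|+2|\eta|$.

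Decomposing $e^{\xi^+(g)}e^{\xi^-(h)}$ in this way, we get
\begin{equation}\label{eq:prod}
gh=\bigl(e^{\xi^-(g)}e^{\Ad z(g)\eta^-}\bigr)\cdot z(g)\,c\,z(h)\cdot\bigl(e^{\Ad z(h)^{-1}\eta^+}e^{\xi^+(h)}\bigr).
\end{equation}
This gives (ii), as well as $s(gh)\leq2r\,s(g)$ and $|\xi^-(gh)|\leq|\xi^-(g)|+4r\,s(g)$. So $\sigma^-(gh)\leq\sigma^-(g)$, and $\sigma^+$ is treated in the same way. The last assertions follow by continuity, since $z=1$ on $N^+$ and on $N^-$.
\end{proof}

We fix such an $r$. By (i), if $(f_n)$ is contracting and $x_n\in G^+$, then $(f_nx_nf_n)$ is contracting.

\begin{lemma}\label{lem:junction}
If $(g_n)$ and $(g'_n)$ are contracting and $h\in\mc O$, then $(g_nhg'_n)$ is contracting, and $z(g_nhg'_n)=z(g_n)\,c_n\,z(g'_n)$ with $c_n\to z(h)$.
\end{lemma}

\begin{proof}
The elements $e^{\xi^+(g_n)}he^{\xi^-(g'_n)}$ tend to $h$, so their coordinates tend to those of $h$. Now compute as in \eqref{eq:prod}.
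\end{proof}

For an open subsemigroup $\mc P\subset Z$, we define
\[\widehat{\mc P}=\bigl\{h\in G^+\bigm| z\bigl(e^{\xi}e^{\xi^-(h)}\bigr)z(h)\in\mc P\text{ for all }\xi\in\mf n^+\text{ with }|\xi|\leq r\bigr\}.\]

\begin{lemma}\label{lem:hat}
The set $\widehat{\mc P}$ is open in $G$ and contains $\mc P\cap G^+$. The semigroup $\mc T$ that it generates satisfies $\mc T\prec\mc P$.
\end{lemma}

\begin{proof}
It is open because $\xi$ ranges over a compact set, and the inclusion is clear. By Lemma~\ref{lem:prod}, every $g\in\mc T$ has $z(g)\in\mc P$ and $|\xi^\pm(g)|<r$.
\end{proof}

\section{Steering the reductive part}\label{sec:rot}

From here to the end of Section~\ref{sec:track}, we fix a full subgroup $\Gamma$. We write
\[Z=Q\rtimes R,\qquad Q=\exp(\mf b)\times U^{\mf b},\qquad R=M\times\exp(\mf t).\]
The group $Q$ is nilpotent and simply connected. For $g\in\mc O$, let $\rho(g)\in R$ be the $R$-component of $z(g)$, and let $\tau(g)\in\mf t$ be the logarithm of its $\exp(\mf t)$-component. Both maps restrict to homomorphisms on $Z$. Our aim is to show that $\rho$ can be adjusted at will by appending elements of $\Gamma$.

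\subsection{Choice of a reference element}

Let $\mf a'=\mf a\cap[\mf s,\mf s]$, which contains $\mf b$. The image of $[\Gamma,\Gamma]$ in $[S,S]$ is Zariski-dense. Let $\ell\subset\mf a'$ be the smallest closed cone containing the Jordan projections of its elements. By \cite{Ben97}, Theorem~1.2, $\ell$ is convex, has nonempty interior in $\mf a'$, and is stable by $-w_0$. So its interior meets $\mf b$. We choose a generic $X_0$ in this interior, and use the notations of Section~\ref{sec:contr}. We put $\Gamma^+=\Gamma\cap G^+$.

Suppose that $b\in[\Gamma,\Gamma]$ has Jordan projection $X\in\mf c$. Some conjugate $b'$ of $b$ in $G$ has hyperbolic part $\exp X$. The centralizer of $X$ is contained in $Z$, so $b'\in M\exp(X)U^{\mf b}$, and the powers of $b'$ are contracting. Conjugating $\Gamma$ does not affect Theorem~\ref{thmA}. We may thus assume that there is an element
\[a\in[\Gamma,\Gamma]\cap Z\quad\text{with hyperbolic part }a_h\in\exp\mf c.\]

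Note that by Zariski-density, every element of $\Gamma$ is a product of two elements of $\Gamma\cap\mc O$.

\begin{lemma}\label{lem:tau}
For every nonzero $\psi\in\mf t^*$, the function $\psi\circ\tau$ is unbounded above on $\Gamma^+$.
\end{lemma}

\begin{proof}
Extend $\psi$ by zero on $\mf b$. Suppose first that $\psi$ does not vanish on $\mf a'$. As $X_0$ is interior to $\ell$, we find $b=hb'h^{-1}$ as above with $\psi(X)>0$. Choose $\gamma\in\Gamma$ such that $\gamma h$ and its inverse lie in $\mc O$. By Lemma~\ref{lem:junction}, the sequence
\[a^n\gamma b^{n^2}\gamma^{-1}a^n=a^n\,(\gamma h)\,b'^{\,n^2}\,(\gamma h)^{-1}a^n\]
is contracting, and $\psi\circ\tau$ takes on it the values $n^2\psi(X)+O(n)$.

If $\psi$ vanishes on $\mf a'$, then $\psi\circ\tau$ is the restriction of a continuous homomorphism $G\to\RR$. It is nontrivial on $A$, hence on $\Gamma$, hence unbounded above on $\Gamma\cap\mc O$. For $\gamma\in\Gamma\cap\mc O$ it has the same value at $\gamma$ and at $a^n\gamma a^n$, which lies in $\Gamma^+$ for large $n$.
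\end{proof}

\subsection{Characters}

The next lemma plays the role of the non-arithmeticity theorem of \cite{Ben00}.

\begin{lemma}\label{lem:char}
Let $Z'$ be an open subgroup of $Z$ containing $z(\Gamma\cap\mc O)$, and let $\chi:Z'\to\RR/\ZZ$ be a continuous homomorphism that vanishes on $z(\Gamma\cap\mc O)$. Let $\varphi\in\mf g^*$ be equal to $d\chi$ on $\mf z$ and to $0$ on $\mf n^\pm$. Then $\varphi$ vanishes on $[\mf g,\mf g]$ and on $\mf a$.
\end{lemma}

\begin{proof}
Let $f$ be the real-valued analytic germ at $0\in\mf g$ that lifts $\chi\circ z\circ\exp$ and vanishes at $0$. Its differential at $0$ is $\varphi$. Put
\[\Phi(\nu,\xi)=f(\Ad(\nu)\xi),\qquad \nu\in N^+,\quad\xi\in\mf n^-.\]
This is a power series in $\xi$ whose coefficients are polynomials in $\nu$.

Take $\gamma,\gamma'\in\Gamma\cap\mc O$, and set $\nu=e^{\xi^+(\gamma)}$ and $\xi=\xi^-(\gamma')$. For large $n$, the element $\gamma a^n\gamma'$ lies in $\mc O$, and
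\[z(\gamma a^n\gamma')=z(\gamma)\,z\bigl(e^{\Ad(\nu a^n)\xi}\bigr)\,a^n\,z(\gamma').\]
Applying $\chi$, we get
\begin{equation}\label{eq:vanish}
\Phi(\nu,\Ad(a)^n\xi)=0\quad\text{for all large }n.
\end{equation}

We claim that $\Phi=0$. Diagonalize $a_h$ on $\mf n^-$, and write $\Phi=\sum_\omega\Phi_\omega$, where $\Phi_\omega$ collects the monomials in $\xi$ that $a_h$ multiplies by $e^{-\omega}$. Only finitely many monomials have $\omega$ below a given bound; in particular each $\Phi_\omega$ is a polynomial. If $\Phi\neq0$, take the least $\omega$ with $\Phi_\omega\neq0$. By \eqref{eq:vanish} and Taylor's formula, the sequence
\[n\longmapsto\Phi_\omega\bigl(\nu,\Ad(aa_h^{-1})^n\xi\bigr)\]
tends to $0$. But it is a linear combination of sequences $n^j\zeta^n$ with $|\zeta|=1$. So it vanishes identically, and $\Phi_\omega(\nu,\xi)=0$. The pairs $(\nu,\xi)$ under consideration are Zariski-dense in $N^+\times\mf n^-$, which is a contradiction.

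The term of $\Phi$ that is linear in $\xi$ now shows that $\varphi$ vanishes on $[\mf n^+,\mf n^-]$. It also vanishes on $[\mf z,\mf z]$, and the remaining brackets lie in $\mf n^\pm$. So it vanishes on $[\mf g,\mf g]$.

Let $T\subset Z^0$ be the connected center of $S$. The form $\varphi$ integrates to a character of $(T\times[S,S])\ltimes U$, which is a finite cover of $G$. So for a suitable integer $k\geq1$, the form $k\varphi$ integrates to a character $G\to\RR/\ZZ$. Since $Z'/Z^0$ is finite, we may choose $k$ so that this character agrees with $k\chi$ on $Z'$. It vanishes on $N^\pm$, hence on $\Gamma\cap\mc O$, hence on $\Gamma$. As $\Gamma$ is full, it vanishes on $A$.
\end{proof}

\subsection{Correctors}

Let $R_\Gamma$ be the set of all limits of sequences $\rho(g_n)$, where $(g_n)$ is a contracting sequence in $\Gamma$. For semisimple $G$, results close to the following one are in \cite{Ben00,GR07}.

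\begin{proposition}\label{prop:R}
The set $R_\Gamma$ is a subgroup of $R$ that contains $R^0$ and $\rho(\Gamma\cap\mc O)$.
\end{proposition}

\begin{proof}
We first show that it is nonempty. By Lemma~\ref{lem:tau} and compactness, there is a finite subset of $\Gamma^+$ that contains, for each unit vector $e\in\mf t$, an element $f$ with
\[\langle\tau(gf)-\tau(g),e\rangle\geq1\quad\text{for all }g\in G^+.\]
These increments of $\tau$ are bounded. So as long as $\tau(g)$ is far enough from a given target, appending one of these elements brings it closer by $\frac12$. We thus find words $f_n$ in these elements, possibly empty, such that $\tau(a^nf_n)+\tau(a^n)$ is bounded. The sequence $(a^nf_na^n)$ is contracting and $\rho$ is bounded on it. So $R_\Gamma\neq\emptyset$.

The set $R_\Gamma$ is closed. By Lemma~\ref{lem:junction}, it is a semigroup, and
\begin{equation}\label{eq:RG}
R_\Gamma\,\rho(\gamma)\,R_\Gamma\subset R_\Gamma\quad\text{for all }\gamma\in\Gamma\cap\mc O.
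\end{equation}
By Lemma~\ref{lem:tau}, the convex cone generated by $\tau(R_\Gamma)$ is therefore $\mf t$. Given $x\in R_\Gamma$, write $\tau(x)+\sum t_i\tau(x_i)=0$ with $x_i\in R_\Gamma$ and $t_i>0$. Approximating the $t_i$ simultaneously by rationals, we get elements $x^n\prod x_i^{n_i}$ of the closed semigroup $xR_\Gamma$ on which $\tau$ is arbitrarily small. So $xR_\Gamma\cap M$ is a nonempty closed subsemigroup of a compact group, and contains $1$. Hence $R_\Gamma$ is a group, and by \eqref{eq:RG} it contains $\rho(\Gamma\cap\mc O)$.

Let $M'$ be the closure of the projection of $R_\Gamma$ to $M$. The semialgebraic set $Z'=M'AU^{\mf b}$ contains $z(\Gamma\cap\mc O)$, which is Zariski-dense in $Z$. So it has the same dimension as $Z$, and $M'\supset M^0$. Put $R'=M'\exp(\mf t)$. The subgroup $\exp(\mf t)$ is central and $R_\Gamma\exp(\mf t)$ is dense in $R'$, so $R_\Gamma$ contains $[R',R']$. If $R_\Gamma\neq R'$, some nontrivial character of $R'$ thus vanishes on $R_\Gamma$. Lemma~\ref{lem:char}, applied to its pullback to $Z'$, shows that it also vanishes on $\exp(\mf t)$. This contradicts the density of $R_\Gamma\exp(\mf t)$.
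\end{proof}

\begin{corollary}\label{cor:corr}
Let $C_R\subset R^0$ be compact and let $\mc V$ be a neighborhood of $1$ in $R$. There is a finite subset of $\Gamma^+$ that contains, for each $x\in C_R$, an element $f$ with
\[x\,\rho\bigl(c(g,f)z(f)\bigr)\in\mc V\quad\text{for all }g\in G^+.\]
\end{corollary}

\begin{proof}
Take $f$ far enough in a contracting sequence on which $\rho$ tends to $x^{-1}$. It then works on a neighborhood of $x$. Conclude by compactness.
\end{proof}

We call these elements \emph{correctors from $C_R$ to $\mc V$}.

\section{The drift cone}\label{sec:drift}

Let $\mf v$ be the vector space $Q/[Q,Q]$. For $g\in\mc O$, let $v(g)\in\mf v$ be the class of $z(g)\rho(g)^{-1}$. On $Z$, we have
\[v(zz')=v(z)+\rho(z)v(z').\]

\begin{definition}
The \emph{drift cone} $D\subset\mf v$ is the set of limits of sequences $t_nv(g_n)$, where $t_n\to0^+$ and $(g_n)$ is a contracting sequence in $\Gamma$ with $\rho(g_n)$ bounded. A contracting sequence in $\Gamma$ is \emph{straight} if $\rho(g_n)\to1$.
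\end{definition}

\subsection{Symmetries}

\begin{lemma}\label{lem:D}\leavevmode
\begin{enumerate}
\item Every element of $D$ comes from a straight sequence, and $D$ is stable by $R_\Gamma$.
\item There is a lift $w$ of $w_0$ such that $-wD\subset D$.
\item The projection $\mf v\to\mf b$ maps $D$ into the closure of $\mf c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=\lim t_nv(g_n)$ be in $D$. For $x\in R_\Gamma$, there is a contracting sequence $(f_n)$ in $\Gamma$ with $\rho(f_n)\to x$. By repeating its terms, we can arrange that $t_nv(f_n)\to0$.

(i) We may assume that $\rho(g_n)$ converges. If $x$ is the inverse of its limit, then $(g_nf_n)$ is straight and still yields $u$. For any $x$, the sequence $(f_ng_n)$ yields $xu$.

(ii) Take $(g_n)$ and $(f_n)$ straight. Let $w_1$ be any lift, and put $g'_n=w_1g_n^{-1}w_1^{-1}$. This sequence is contracting, with $z(g'_n)=w_1z(g_n)^{-1}w_1^{-1}$. So $\rho(g'_n)\to1$ and $t_nv(g'_n)\to-w_1u$. Choose $\gamma\in\Gamma$, independent of $u$, such that $h=\gamma w_1^{-1}$ and $h^{-1}$ lie in $\mc O$. By Lemma~\ref{lem:junction}, the sequence
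\[f_n\gamma g_n^{-1}\gamma^{-1}f_n=f_n\,h\,g'_n\,h^{-1}f_n\]
shows that $-\rho(h)w_1u\in D$. By (i), we may drop the $\exp(\mf t)$-component of $\rho(h)$. What remains of $\rho(h)w_1$ is the required lift.

(iii) As soon as $s(g_n)<1$, the $A$-component of $z(g_n)$ lies in $\exp\mf c$; and $\tau(g_n)$ is bounded.
\end{proof}

We fix this lift $w$ until the end of Section~\ref{sec:track}.

\subsection{The drift cone spans}

For an abelian unipotent radical, Sambarino \cite{Sam24} proved that the cone generated by the Margulis invariants has nonempty interior. We need a statement that also covers the directions in which $R$ acts nontrivially.

\begin{proposition}\label{prop:span}
The set $D$ spans $\mf v$.
\end{proposition}

\begin{proof}
The span of $D$ is stable by $R^0$, so it is the sum of its weight spaces for $\mf t$. Since $\mf b$ acts trivially on $\mf v$, these are weight spaces for $\mf a$, and by \eqref{eq:M} the span is stable by $R$. Suppose that it is not $\mf v$. Let $E$ be an irreducible quotient of the $R$-module $\mf v$ in which $D$ maps to $0$. Write $\bar v$ for the image of $v$ in $E$.

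\medskip\noindent\emph{Step 1: $\bar v(g_n)\to0$ for every straight sequence.}
Otherwise we may assume that $|\bar v(g_n)|\geq\eps>0$ and that $\bar v(g_n)/|\bar v(g_n)|$ tends to some $e$. Choose a compact neighborhood $\mc V$ of $1$ in $R^0$ with $\langle xe,e\rangle\geq\frac34$ for all $x\in\mc V^2$. Fix correctors from $\mc V^2$ to $\mc V$. Appending one of them to an element $h\in G^+$ with $\rho(h)\in\mc V^2$ changes $\bar v$ by at most a constant $\Lambda$. Fix an integer $p$ with $p\eps/2\geq\Lambda+1$.

Let $g=g_n$ with $n$ large. The errors $c(\cdot,g)$ and the element $\rho(g)$ are then close to $1$. So for every $h\in G^+$ with $\rho(h)\in\mc V$ and every $j=1,\dots,p$,
\[\rho(hg^j)\in\mc V^2\quad\text{and}\quad\langle\bar v(hg^j)-\bar v(hg^{j-1}),e\rangle\geq\eps/2.\]
Put $h_0=g$, and let $h_{m+1}$ be $h_mg^p$ followed by a suitable corrector. Then $\rho(h_m)\in\mc V$, $|v(h_m)|=O(m)$ and $\langle\bar v(h_m),e\rangle\geq m$. Take a straight sequence $(f_m)$ with $v(f_m)=o(m)$. The contracting sequence $(f_mh_mf_m)$ shows that every limit point of $v(h_m)/m$ lies in $D$. Such a point has nonzero image in $E$, a contradiction.

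\medskip\noindent\emph{Step 2: the image of $z(\Gamma\cap\mc O)$ in $E\rtimes R$ lies in a closed subgroup $\widetilde R$ that projects isomorphically onto $R_\Gamma$.}
Let $\widetilde R$ be the set of limits of $(\bar v(g_n),\rho(g_n))$ for contracting sequences in $\Gamma$. It is a closed semigroup. By Step 1, it meets $E$ in the identity only. It contains the image of $z(\gamma)$ for $\gamma\in\Gamma\cap\mc O$: use $(g_n\gamma g_n)$ with $(g_n)$ straight.

Now let $(g_n)$ and $(h_n)$ be contracting sequences in $\Gamma$ on which $\rho$ has mutually inverse limits. By Step 1, $\bar v(g_nh_m)\to0$ when both $n$ and $m$ tend to infinity. Fixing a large $m$, we see that $\bar v(g_n)$ is bounded; by symmetry, so is $\bar v(h_n)$. Along a subsequence, the two sequences thus have mutually inverse limits in $E\rtimes R$. So $\widetilde R$ is a group and projects onto $R_\Gamma$. A continuous bijective homomorphism between these Lie groups is an isomorphism.

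\medskip\noindent\emph{Step 3: conclusion.}
Suppose that $R^0$ acts nontrivially on $E$. By irreducibility, either some element of $\exp(\mf t)$ acts by a scalar other than $1$, or $M^0$ fixes no nonzero vector. In both cases, some normal subgroup of $\widetilde R$ has exactly one fixed point for the affine action on $E$. This point is fixed by $\widetilde R$, hence by $z(\Gamma\cap\mc O)$. On the other hand $\mf b$, being fixed by $R$, maps to $0$ in $E$. So the affine action of $Z=L\ltimes U^{\mf b}$ on $E$ is algebraic, and it is transitive. This contradicts the Zariski-density of $z(\Gamma\cap\mc O)$.

So $R^0$ acts trivially, and by \eqref{eq:M} so does $R$. Then $E=\RR$, and $\widetilde R$ is the graph of $\psi\circ\tau$ for some $\psi\in\mf t^*$. The homomorphism $\chi=\bar v-\psi\circ\tau$ from $Z$ to $\RR$ is nonzero on $Q$ and vanishes on $z(\Gamma\cap\mc O)$. Apply Lemma~\ref{lem:char} to $\chi$ modulo $\ZZ$. The form $\varphi$ vanishes on $[\mf g,\mf g]+\mf a+\mf m$, which contains $\mf s$. So the formula $e^\xi x\mapsto\varphi(\xi)$, for $\xi\in\mf u$ and $x\in S$, defines a nonzero polynomial homomorphism $G\to\RR$. It agrees with $\chi\circ z$ on $\mc O$, so it vanishes on the Zariski-dense set $\Gamma\cap\mc O$. This is again a contradiction.
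\end{proof}

\section{Following a semigroup}\label{sec:track}

In this section we prove Theorem~\ref{thmA}.

\subsection{The graded group}

We identify $Q$ with $\mf q$ by the exponential map. The group generated by $L$ and $w$ acts completely reducibly on $\mf q$. So it preserves a decomposition $\mf q=\mf v_1\oplus\dots\oplus\mf v_d$ for which the spaces $\mf q_j=\bigoplus_{i\geq j}\mf v_i$ form the lower central series. We identify $\mf v_1$ with $\mf v$. For $t>0$, let $\delta_t$ act on $\mf v_j$ as multiplication by $t^j$, and put
\[x*_tx'=\delta_{1/t}(\delta_tx\cdot\delta_tx').\]
By the Campbell--Hausdorff formula, this is a polynomial in $x$, $x'$ and $1/t$. As $t\to\infty$, it converges to the law $*$ of the associated graded group, whose Lie algebra is generated by $\mf v_1$.

Let $\mc D$ be the subsemigroup of $(\mf q,*)$ generated by $D$. Let $J$ be the compact group of linear maps of $\mf q$ generated by $\Ad M^0$ and $-\Ad w$. Its elements are automorphisms or anti-automorphisms of $(\mf q,*)$. Some positive power of $-\Ad w$ lies in $\Ad M^0$, so by Lemma~\ref{lem:D} the group $J$ preserves $D$ and $\mc D$.

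\begin{lemma}\label{lem:eta}
The interior of $\mc D$ contains a point $\eta$ fixed by $J$.
\end{lemma}

\begin{proof}
Consider all the maps $(t_1,\dots,t_k)\mapsto t_1u_1*\dots*t_ku_k$ with $u_i\in D$ and $t_i>0$. Choose such a map, and a point, where the rank is the largest possible. The image of a small neighborhood of this point is a submanifold contained in $\mc D$. By maximality, the left-invariant vector fields given by $D$ are tangent to it, and then so are their brackets. By Proposition~\ref{prop:span}, it is open. Thus the interior $\mc D^\circ$ is a nonempty $J$-invariant semigroup.

We show by induction on $j$ that $x+\mf q_j$ meets $\mc D^\circ$ for some $J$-fixed $x$. For $j=1$, take $x=0$. Given $x$ at stage $j$, let $\Omega$ be the set of $c\in\mf v_j$ such that $x+c+\mf q_{j+1}$ meets $\mc D^\circ$. It is open, nonempty and $J$-invariant. The barycenter $\bar c$ of a $J$-orbit in $\Omega$ is fixed by $J$ and lies in the convex hull of $\Omega$. As $\Omega$ is open, $\bar c$ is the arithmetic mean of some points $c_1,\dots,c_k$ of $\Omega$. Modulo $\mf q_{j+1}$, the space $\mf v_j$ is central, so
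\[(x+c_1)*\dots*(x+c_k)\equiv k(x+\bar c).\]
Hence $k(x+\bar c)$ works at stage $j+1$. Stage $d+1$ is the lemma.
\end{proof}

\subsection{Large-scale approximation}

\begin{lemma}\label{lem:approx}
Let $\Omega\subset\mf q$ be a neighborhood of a point $x\in\mc D$, let $C_R\subset R^0$ be compact, and let $\mc V$ be a neighborhood of $1$ in $R$. For all large enough $t$, the following holds: for every $g\in G^+$ and $\varrho\in C_R$, there is $f\in\Gamma^+$ with
\[\varrho\,z(g)^{-1}z(gf)\in\delta_t(\Omega)\,\mc V.\]
\end{lemma}

\begin{proof}
Write $x=u_1*\dots*u_k$ with $u_i\in D$, and let $\theta>0$ be small. We may assume that $\mc V$ is a compact subset of $R^0$, and that the elements of $\mc V^2$ act on $\mf v$ within $\theta$ of the identity. Fix correctors from $C_R\cup\mc V^2$ to $\mc V$. By Lemma~\ref{lem:D}~(i), there are $g_i\in\Gamma^+$ and $t_i>0$ such that, for every $h\in G^+$ and every corrector $f'$,
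\[\rho\bigl(c(h,g_i)z(g_i)\bigr)\in\mc V,\qquad\bigl|t_iv\bigl(c(h,g_i)z(g_i)\bigr)-u_i\bigr|\leq\theta,\qquad t_i\bigl|v\bigl(c(h,f')z(f')\bigr)\bigr|\leq\theta.\]

We build $f$ from left to right, while following the element $\varrho\,z(g)^{-1}z(gf)$. Each new letter $l$ multiplies it on the right by some $c(h,l)z(l)$. We start with a corrector that brings its $R$-component into $\mc V$. Then, for $i=1,\dots,k$ in turn, we append $\lfloor tt_i\rfloor$ \emph{blocks of type $i$}. Such a block consists of $g_i$, followed by a corrector that brings the $R$-component back from $\mc V^2$ to $\mc V$. In the end
\[\varrho\,z(g)^{-1}z(gf)\in q_0q_1\cdots q_N\,\mc V,\]
where $q_0\in Q$ comes from the first corrector and $q_j\in Q$ from the $j$-th block. All the $q_j$ lie in a compact set independent of $t$, $g$ and $\varrho$. For a block of type $i$, we have $t_iv(q_j)=u_i+O(\theta)$, with a constant depending only on $x$.

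Now $\delta_{1/t}(q_0\cdots q_N)$ is the product of the elements $\delta_{1/t}q_j$ for the law $*_t$. So it is the endpoint of a curve that starts at $\delta_{1/t}q_0$ and, for each block of type $i$, follows during time $1/(tt_i)$ the left-invariant vector field of $(\mf q,*_t)$ given by
\[tt_i\,\delta_{1/t}q_j=u_i+O(\theta)+O_\theta(1/t).\]
As $t\to\infty$, the starting point tends to $0$, and the total time spent on blocks of type $i$ tends to $1$. Moreover the left-invariant fields of $*_t$ converge locally to those of $*$, with their derivatives. By Gr\"onwall's lemma, the endpoint is within $O(\theta)$ of $x$ for large $t$, uniformly in $g$ and $\varrho$. It lies in $\Omega$ if $\theta$ was chosen small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

Take $\eta$ from Lemma~\ref{lem:eta}, and a closed ball $B\subset\mf q$ centered at $0$ such that $(-b)*\eta\in\mc D$ for all $b\in B$. Let $C_R$ and $\mc V$ be compact neighborhoods of $1$ in $R^0$, with $\mc V$ contained in the interior of $C_R$. For $t>0$, put
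\[y=\delta_t\eta,\qquad C=\delta_t(B)\,C_R,\qquad C'=\delta_t(\tfrac12B)\,\mc V.\]
We claim that for $t$ large enough,
\begin{equation}\label{eq:step}
\forall e\in C,\ \forall g\in\Gamma^+,\ \exists f\in\Gamma^+,\qquad y^{-1}e\,z(g)^{-1}z(gf)\in C'.
\end{equation}
Indeed, let $b_0\in B$ and $x=(-b_0)*\eta$. Since $(-\eta)*b_0*x=0$, there are neighborhoods $\Omega_0$ of $b_0$ and $\Omega$ of $x$ such that $(-\eta)*_t\Omega_0*_t\Omega\subset\frac12B$ for large $t$. Lemma~\ref{lem:approx} then gives \eqref{eq:step} for all $e\in\delta_t(\Omega_0)C_R$. Finitely many sets $\Omega_0$ cover $B$, which proves the claim. We fix such a $t$.

The element $y$ is symmetric. Indeed, it is fixed by $J$, so it commutes with $M^0$ and satisfies $wyw^{-1}=y^{-1}$. The projection $\mf q\to\mf b$ is an open homomorphism for $*$, and by Lemma~\ref{lem:D}~(iii) it maps $\mc D$ into $\overline{\mf c}$. No weight of $\mf n^\pm$ vanishes on $\mf b$, so the images of $\eta$ and of $y$ lie in $\mf c\cap\mf b$. Every vector of this set is generic.

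The compact set $C'$ lies in the interior of $C$. So there is an open neighborhood $\mc U$ of $y$ in $Z$ with $\mc U^{-1}yC'\subset C$. Let $\mc P$ be the open semigroup generated by $\mc U$, and fix $g_0\in\Gamma^+$. Given $y_1,y_2,\dots$ in $\mc U$, we construct $g_m\in\Gamma^+$ such that
\[e_m=(y_1\cdots y_m)^{-1}z(g_0)^{-1}z(g_m)\in C.\]
We have $e_0=1$. Given $g_m$, apply \eqref{eq:step} to $e_m$ and $g_m$, and put $g_{m+1}=g_mf$. Then
\[e_{m+1}=y_{m+1}^{-1}\,e_m\,z(g_m)^{-1}z(g_mf)\in y_{m+1}^{-1}yC'\subset C.\]
Hence $\mc P\subset z(g_0)^{-1}z(\Gamma^+)C^{-1}$. Since $\xi^\pm$ are bounded on $\Gamma^+$, this gives $\mc P\prec\Gamma$. \qed

\section{Construction of the group}\label{sec:constr}

We now prove Theorem~\ref{thmB}, and then the Main Theorem. Let $y=\exp(X_0)u$ be symmetric, let $w$ be a lift that inverts it, and let $\mc P\subset Z$ be an open semigroup containing it. We use Section~\ref{sec:contr} with this $X_0$.

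\subsection{Absorbing errors}

\begin{lemma}\label{lem:absorb}
For every $c\in Z^0$, we have $cy^m\in\mc P$ for all large $m$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of $c$ such that $cy^m\in\mc P$ for some $m\geq1$, hence for all larger $m$. Put $Z_0=Z^0$, $Z_1=Q$, and $Z_{j+1}=[Q,Z_j]$ for $j\geq1$. These groups are connected and eventually trivial, and $y$ acts trivially on each quotient $Z_j/Z_{j+1}$.

If $c_1,\dots,c_m\in Z_j$ lie in the neighborhood $\mc Py^{-1}$ of $1$, then $(c_1y)\cdots(c_my)y^{-m}$ lies in $\Delta\cap Z_j$ and is congruent to $c_1\cdots c_m$ modulo $Z_{j+1}$. So $\Delta\cap Z_j$ maps onto $Z_j/Z_{j+1}$.

We deduce by induction that $\Delta$ meets $cZ_j$ for every $j$. For $j=0$, it contains $1$. Suppose that $d\in cZ_j$ and $dy^m\in\mc P$. Pick $d'\in\Delta\cap Z_j$ congruent to $d^{-1}c$ modulo $Z_{j+1}$. Then $dy^md'y^{-m}$ lies in $\Delta\cap cZ_{j+1}$.
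\end{proof}

\subsection{Position of the generators}

Let $M_y$ be the centralizer of $y$ in $M$. It contains $M^0$ and $w^2$, and is normalized by $w$. Put
\[N_S^\pm=N^\pm\cap S,\qquad P=M_yAN_S^+,\qquad\mc C=PwP.\]
The set $\mc C$ is open in $S$ and stable by inversion.

\begin{lemma}\label{lem:sign}
The set $\mc C$ meets $N_S^-$.
\end{lemma}

\begin{proof}
Let $w_0=s_1\cdots s_l$ be a reduced expression. Let $\beta_j$ be the positive restricted root whose reflection is $s_j$ and whose double is not a root. Choose a homomorphism $\SL_2(\RR)\to S$ associated with $\beta_j$ and compatible with the Cartan involutions. For $\eps=\pm1$, we have
\[\begin{pmatrix}1&0\\\eps&1\end{pmatrix}=\begin{pmatrix}1&\eps\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}^{\eps}\begin{pmatrix}1&\eps\\0&1\end{pmatrix}.\]
This gives a representative $k_j\in K$ of $s_j$, with $k_j^2=m_{\beta_j}$, such that $N_S^-$ meets $N_S^+k_j^{\eps}N_S^+$ for both signs. The expression being reduced, for every choice of signs $N_S^-$ meets
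\[(N_S^+k_1^{\eps_1}N_S^+)\cdots(N_S^+k_l^{\eps_l}N_S^+)=N_S^+\,k_1^{\eps_1}\cdots k_l^{\eps_l}\,N_S^+.\]
Changing $\eps_j$ multiplies $k_1^{\eps_1}\cdots k_l^{\eps_l}$ on the left by $m_\beta$, where $\beta=s_1\cdots s_{j-1}\beta_j$. These $\beta$ are all the positive roots whose double is not a root. If $2\beta$ is a root, then $m_\beta=m_{2\beta}^2=1$. So the products $k_1^{\eps_1}\cdots k_l^{\eps_l}$ fill a coset of $F$. By \eqref{eq:M}, one of them lies in $M^0w$.
\end{proof}

Fix $k\geq2$. Let $i\mapsto\bar\imath$ be the involution of $\{1,\dots,2k\}$ that exchanges $i$ and $i+k$.

\begin{lemma}\label{lem:frames}
There are $h_1,\dots,h_{2k}\in S$ such that $h_{i+k}=h_iw$ for $i\leq k$, and
\[h_i^{-1}h_j\in N^-M_yAN^+\quad\text{whenever }j\neq\bar\imath.\]
\end{lemma}

\begin{proof}
Take $\nu\in\mc C\cap N_S^-$, and put $f_j=e^{jTX_0}\nu e^{-jTX_0}$. For $i<j$, the element $f_i^{-1}f_j$ is conjugate under $A$ to $\nu^{-1}f_{j-i}$, which tends to $\nu^{-1}\in\mc C$ as $T\to\infty$. So for large $T$, we have $f_i^{-1}f_j\in\mc C$ for all distinct $i,j\leq2k$.

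For $i\leq k$, write $f_i^{-1}f_{i+k}=p_iwp'_i$ with $p_i,p'_i\in P$. Put $h_i=f_ip_i$ and $h_{i+k}=h_iw$. Then $h_j\in f_jP$ for every $j$. For $j\neq\bar\imath$, we get
\[h_i^{-1}h_j=w^{\pm1}h_{\bar\imath}^{-1}h_j\in w^{\pm1}\mc C=N_S^-M_yAN_S^+.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

We replace $\mc P$ by the intersection of its conjugates under the compact group $M_y$, which is still an open semigroup containing $y$. Then $\mc P_1=\mc PM_y$ is an open semigroup, and $\mc P_1\prec\mc P$.

For $j\neq\bar\imath$, put $x_{ij}=y^mh_i^{-1}h_jy^m$. As $m\to\infty$, this sequence is contracting, and
\[z(x_{ij})=y\cdot y^{m-1}z(h_i^{-1}h_j)\,y^m.\]
For large $m$, the second factor lies in $\mc P_1$ by Lemmas~\ref{lem:absorb} and~\ref{lem:frames}. Also $z(e^\xi e^{\xi^-(x_{ij})})\,y\in\mc P$ for all $\xi\in\mf n^+$ with $|\xi|\leq r$, since $\xi^-(x_{ij})\to0$. So we can fix $m$ such that every $x_{ij}$ lies in $\widehat{\mc P}_1$.

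Put $q_i=y^mh_i^{-1}$. For $(g_1,\dots,g_k)\in G^k$, write $g_{i+k}=g_i^{-1}$, and consider the condition
\begin{equation}\label{eq:open}
q_i\,g_j\,q_j^{-1}\in\widehat{\mc P}_1\quad\text{whenever }j\neq\bar\imath.
\end{equation}
This condition is open. It holds for $g_i=h_iy^{2m}h_i^{-1}$: this formula is compatible with $g_{i+k}=g_i^{-1}$ because $wyw^{-1}=y^{-1}$, and it gives $q_ig_jq_j^{-1}=x_{ij}$.

Take any tuple that satisfies \eqref{eq:open}, and let $\Gamma$ be the group that it generates. A reduced word of length $l\geq2$ can be written
\[g_{i_1}\cdots g_{i_l}=\bigl(g_{i_1}q_{i_1}^{-1}\bigr)\,x\,q_{i_l},\qquad x=\prod_{j=2}^lq_{i_{j-1}}g_{i_j}q_{i_j}^{-1}.\]
The outer factors take finitely many values, and $x$ is a product of elements of $\widehat{\mc P}_1$. By Lemma~\ref{lem:hat}, we get $\Gamma\prec\mc P_1\prec\mc P$. By Lemma~\ref{lem:prod}, we have $s(x)\leq2^{2-l}$ while $\xi^\pm(x)$ stay bounded. So reduced words leave every compact subset of $G$ as their length grows. Hence $\Gamma$ is discrete and freely generated by the tuple. \qed

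\subsection{Proof of the Main Theorem}

Theorem~\ref{thmA} gives (i)$\Rightarrow$(iv), and Theorem~\ref{thmB} gives (iv)$\Rightarrow$(ii).

For (iii)$\Rightarrow$(iv), intersect the semigroup with $Z$. For (iv)$\Rightarrow$(iii), use Lemma~\ref{lem:hat}: a large power of the symmetric element is still symmetric, and lies in $\mc P\cap G^+$.

For (ii)$\Rightarrow$(i), take $k=2\dim G$. It suffices to find generators of a full subgroup in any $k$ prescribed nonempty open subsets of $G$. We choose the first $\dim G$ of them one after the other. Let $H$ be the Zariski closure of the group generated so far. If $\dim H<\dim G$, the sets $\{g\mid g^m\in H\}$ for $m\geq1$ are proper Zariski-closed subsets of $G$. By Baire's theorem, we can take the next generator outside all of them, and this increases $\dim H$. So we reach a Zariski-dense group. By Kronecker's theorem, we can choose the other $\dim G$ generators so as to generate a dense subgroup of the connected abelian Lie group $G/\overline{[G,G]}$, whose dimension is less than $\dim G$. \qed

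\section{Affine actions}\label{sec:affine}

\subsection{Proof of Corollary~\ref{corAff}}

(i) Suppose that $w_0$ acts nontrivially on $V^L$. Choose a nonzero $v\in V^L$ with $w_0v=-v$, and an $L$-invariant linear form $\varphi$ on $V$ with $\varphi(v)=2$. For generic $X_0$, the affine map
\begin{equation}\label{eq:y}
y:x\longmapsto\exp(X_0)x+v
\end{equation}
is a symmetric element of $S\ltimes V$. Every $z\in Z$ close to $y$ increases $\varphi$ by a constant larger than $1$. So a small neighborhood of $y$ in $Z$ generates a semigroup that acts properly, and the Main Theorem applies.

Conversely, let $\Gamma$ be properly discontinuous with Zariski-dense linear part. After a change of origin, it is Zariski-dense in $S\ltimes V'$ for a subrepresentation $V'$. The Main Theorem gives a symmetric element of this group, lying in an open semigroup that acts properly. It has the form \eqref{eq:y}, where $v$ is fixed by $M^0\exp(\mf b)$ and $wv=-v$. By \eqref{eq:M}, the zero weight component $v_0$ of $v$ lies in $V^L$, and $w_0v_0=-v_0$.

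Suppose that $v_0=0$. Take $X\in\mf a$ close to $X_0$ and outside the kernels of all nonzero weights. The map $x\mapsto\exp(X)x+v$ lies in the semigroup, has a fixed point, and has unbounded powers. This contradicts properness. So $v_0\neq0$.

(ii) Passing to a subgroup of finite index, we may assume that $\Gamma$ lies in the identity component of its Zariski closure. Then $[\Gamma,\Gamma]$ is Zariski-dense in the derived group of this component, which has the form $G=S\ltimes U$. By the Tits alternative \cite{Tit72}, $G$ contains a discrete nonabelian free group, so $S$ is noncompact. We take an origin fixed by $S$.

The Main Theorem gives a symmetric element $y\in G$ whose positive powers act properly. It commutes with $M^0\exp(\mf b)$, so it preserves the fixed set of this group. As $V$ is non-swinging, this fixed set is $V^L$, by \eqref{eq:M}. If $w_0$ acted trivially on $V^L$, the relation $wyw^{-1}=y^{-1}$ would force $y^2$ to fix the origin. This is impossible, as the powers of $y^2$ are unbounded. \qed

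\subsection{Proof of Theorem~\ref{thmHeis}}

Let $G$ be the group of block matrices
\[\begin{pmatrix}1&p&c\\0&g&q\\0&0&1\end{pmatrix},\qquad g\in\SL_n(\RR),\quad p\in(\RR^n)^*,\quad q\in\RR^n,\quad c\in\RR.\]
Its unipotent radical is $H_{2n+1}$. In the coordinates $(p,q,c)$ of $H_{2n+1}$, which we rename $(\xi,\eta,\zeta)$, the action of $G$ on $G/\SL_n(\RR)$ is
\begin{equation}\label{eq:heis}
(\xi,\eta,\zeta)\longmapsto\bigl((\xi+p)g^{-1},\ g\eta+q,\ \zeta+p\eta+c\bigr).
\end{equation}
This action is affine and faithful. The space $V^L$ is the $\zeta$-axis, on which $\SL_n(\RR)$ acts trivially.

We take $\mf a$ diagonal, and let $e$ be the middle vector of the standard basis. Then $U^{\mf b}$ is given by $p\in\RR e^*$ and $q\in\RR e$. For $z\in Z^0$, we may thus regard $p(z)$, $q(z)$ and $c(z)$ as real numbers. Let $t(z)>0$ be the middle entry of the diagonal matrix $g$. We have
\[p(zz')=p(z)t(z')+p(z'),\qquad q(zz')=q(z)+t(z)q(z'),\qquad c(zz')=c(z)+c(z')+p(z)q(z').\]

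Let $w\in\SO(n)$ be an antidiagonal matrix with middle entry $-1$, and put $\iota(z)=wz^{-1}w^{-1}$. Let $u\in U^{\mf b}$ be given by $(p,q,c)=(1,1,\frac12)$. Both $u^{-1}$ and $wuw^{-1}$ are given by $(-1,-1,\frac12)$. So $y=\exp(X_0)u$ is symmetric for any generic $X_0$.

Choose a relatively compact, $\iota$-invariant open neighborhood $\mc U$ of $y$ in $Z^0$, on which $p>0$, $q>0$ and $c>\frac14$. The set $\mc U^m$ of products of $m$ of its elements is $\iota$-invariant. By the formulas above,
\begin{equation}\label{eq:c}
c>m/4\quad\text{on }\mc U^m.
\end{equation}

Let $C$ be the cube of points with all coordinates in $[-T,T]$; it is stable by $w$. Suppose that $z\in\mc U^m$ satisfies $zC\cap C\neq\emptyset$. Then so does $\iota(z)$, and $t(\iota(z))=1/t(z)$. So we may assume that $t(z)\leq1$. The middle coordinate of the first component of \eqref{eq:heis} then gives $|p(z)|\leq2T$. The last component gives $|c(z)|\leq2T+2T^2$. By \eqref{eq:c}, $m$ is bounded in terms of $T$.

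Hence the semigroup generated by $\mc U$ acts properly. By the Main Theorem, and the choice of generators in the proof of (ii)$\Rightarrow$(i), $G$ has a Zariski-dense free subgroup that acts properly discontinuously. \qed

\end{document}
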